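# Which dissipation stabilizes a uniform magnetic field? A complete classification for 3D incompressible MHD

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider incompressible MHD on $\mathbb R^3$ near a uniform field parallel to a coordinate axis. The three viscosities and three resistivities may each vanish, which gives 64 dissipation patterns. We prove that exactly 34 are Lyapunov stable in high Sobolev norms. For these, every sufficiently regular datum, however large, gives a global solution once the field is strong enough. For the other 30, arbitrarily small smooth compactly supported perturbations become arbitrarily large, and bounded solutions are non-generic. The unstable systems include viscous non-resistive MHD and inviscid resistive MHD.

## 1. Introduction

A perturbation $F=(u,b)$ of the equilibrium $(0,\Lambda e_2)$ solves

$$
\begin{aligned}
\partial_tu+u\cdot\nabla u+Au+\nabla p&=b\cdot\nabla b+\Lambda\partial_2b,\\
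\partial_tb+u\cdot\nabla b+Bb&=b\cdot\nabla u+\Lambda\partial_2u,\qquad \operatorname{div}u=\operatorname{div}b=0,
\end{aligned}\tag{1.1}
$$

where $A=-\sum\mu_i\partial_i^2$, $B=-\sum\nu_i\partial_i^2$ and $\mu_i,\nu_i\ge0$. The *pattern* $(I|J)$ lists the indices with $\mu_i>0$ and those with $\nu_i>0$. We ask which patterns keep small $H^s$ perturbations small for all time.

### Previous results

The case of full dissipation is classical. Weaker patterns have been treated one at a time. With the axes labelled as in (1.1):

- Wu and Zhu [WZ] proved $H^3$ stability for $(12|3)$.
- Lin, Wu and Zhu [LWZ1] proved $H^4$ stability for $(1|12)$. Lai, Wu, Zhang and Zhao [LWZZ] lowered this to $H^3$ and noted that their method covers $(12|1)$.
- Lin, Qian and Zhou [LQZ], whose paper is our starting point, treat $(12|1)$ in $H^2$. They allow large third components if the other components are exponentially small in terms of them.

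Ideal MHD is stable under spatially localized perturbations [BSS, HXY, CL]. Viscous non-resistive MHD is stable under additional decay or structural hypotheses [AZ, DZ]. With full viscosity and resistivity, Jiang, Ren and Zhou [JRZ] obtained large global solutions for strong fields. To my knowledge, no pattern had been shown to be unstable in high Sobolev norms on $\mathbb R^3$.

### New results

The answer is the condition

$$
\mu_1+\mu_3>0,\qquad \nu_1+\nu_3>0,\qquad \mu_i+\nu_i>0\ \text{ for at least two indices } i. \tag{$\star$}
$$

It holds for $6\cdot6-2=34$ patterns. Throughout, data are divergence free, Sobolev indices are integers, and $T^*$ is the lifespan.

**Theorem 1 (stability).** *Assume $(\star)$ and $s\ge8$. There are $\varepsilon_0,C>0$, independent of $\Lambda\ge1$, such that $\|F_0\|_{H^s}\le\varepsilon_0$ implies $T^*=\infty$ and*
$$\sup_{t\ge0}\|F(t)\|_{H^s}\le C\|F_0\|_{H^s},\qquad \lim_{t\to\infty}\|F(t)\|_{W^{1,\infty}}=0.$$

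The scaling $F=\Lambda F'(\Lambda^2t,\Lambda x)$ then gives stability for every $\Lambda>0$.

**Theorem 2 (large data).** *Assume $(\star)$ and $s\ge8$. For every $F_0\in H^{s+1}$ there is $\Lambda_0$ such that, for $\Lambda\ge\Lambda_0$, the solution is global, is bounded in $H^s$, and tends to zero in $W^{1,\infty}$.*

**Theorem 3 (instability).** *Assume that $(\star)$ fails, and fix any $\Lambda\ge0$ and $s\ge3$.*

*(a) For all $\varepsilon,M>0$ there is $F_0\in C_c^\infty$ with $\|F_0\|_{H^s}\le\varepsilon$ such that either $T^*<\infty$ or $\sup_t\|\nabla F(t)\|_{L^2}\ge M$.*

*(b) The data whose solutions are global and bounded in $H^3$ form a meagre subset of the divergence-free fields in $H^s$.*

Thus, **for $\Lambda>0$ and $s\ge8$, the uniform field is stable in $H^s$ if and only if $(\star)$ holds.** In particular:

- The pattern $(1|3)$, with a single direction of dissipation in each equation, is stable.
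- Ideal, viscous non-resistive, and inviscid resistive MHD are unstable, however strong the field. The extra hypotheses in [BSS, HXY, CL, AZ, DZ] cannot be replaced by smallness in any $H^s$.
- The 3D Navier–Stokes equations with viscosity in only one direction are unstable in every $H^s$, $s\ge3$: take $\Lambda=0$ and $b=0$ in case (I) of Section 6. This answers the stability question raised in [WZ, LWZ2].

We do not decide whether the growth in Theorem 3 involves finite-time blow-up, and we have not optimized $s$.

The main difficulty in Theorem 1 concerns $(1|3)$, $(1|13)$, $(1|23)$, $(1|123)$ and their mirror images. There the known normal forms leave a cubic term that cannot be integrated by parts. We remove it with a matrix gauge transformation along approximate field lines, damped at a rate set by the solution's own energy density. The use of a gauge is in the spirit of Cole–Hopf and of [T].

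### Standard facts

Write $\|\cdot\|$ for the $L^2(\mathbb R^3)$ norm. For $s\ge3$, (1.1) has a unique maximal solution in $C([0,T^*);H^s)$, depending continuously on the datum. Higher regularity persists, and $T^*<\infty$ forces the $H^3$ norm to be unbounded. The usual energy method applies (cf. [MB, Ch. 3]), because the linear terms have constant coefficients and increase no Sobolev norm.

An *approximate solution* is a divergence-free pair $\bar F$ satisfying (1.1), for some pressure, up to a residual $R$. For $k\ge3$, the quantity $y=\|F-\bar F\|_{H^k}$ obeys
$$y'\le C_k(\|\bar F\|_{H^{k+1}}+y)y+\|R\|_{H^k},$$
with $C_k$ independent of $\Lambda$. This gives the following principle.

**(P)** *Suppose a sequence of approximate solutions is bounded in $C([0,T];H^{k+1})$ and the residuals tend to zero in $L^1(0,T;H^k)$. Then the solutions with the same data eventually exist on $[0,T]$, and the differences tend to zero in $C([0,T];H^k)$.*

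By density, we also have
$$\|f(\cdot+a)\,g\|_{H^k}\to0\quad\text{as }|a|\to\infty,\qquad f,g\in H^k. \tag{1.2}$$

## 2. Dissipation and product estimates

In Sections 2–4 we assume $(\star)$, $s\ge8$ and $\Lambda\ge1$. Constants depend only on $s,\mu,\nu$. After exchanging $x_1$ and $x_3$ if necessary, there are two cases.

- **Case 1:** $\mu_1>0$ and $\nu_3>0$.
- **Case 2:** $\mu_1,\nu_1>0$, $\ \mu_2+\nu_2>0$, and $\mu_3=\nu_3=0$.

Let $\alpha(\xi),\beta(\xi)$ be the symbols of $A,B$, and put
$$r=(\alpha+\beta)^{1/2},\qquad \omega=\min(r,|\xi_2|/|\xi|).$$
Let $F$ be a nonzero $H^\infty$ solution on $[0,T]$, with $\varepsilon=\sup_{[0,T]}\|F\|_{H^s}$ sufficiently small. Define
$$d_0^2=\|A^{1/2}u\|_{H^s}^2+\|B^{1/2}b\|_{H^s}^2,\qquad d^2=d_0^2+\|\omega(D)F\|_{H^s}^2.$$

In the following definitions, $f,f'$ are components of $F$ and $m$ is a bounded multiplier.

- $G$ is *$k$-good* if $\|G\|_{H^k}\lesssim d$, and *good* if it is $0$-good.
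- A *linear term of order $k$* is a finite sum of terms $m(D)\partial^\sigma f$ with $|\sigma|\le k$. It is *low* if $k\le s-2$.
- A *quadratic term* is a finite sum of terms $m(D)\partial^\sigma(ff')$ with $|\sigma|\le s-2$.

Let $\operatorname{med}(\xi)$ be the median of $|\xi_1|,|\xi_2|,|\xi_3|$. In Case 1, $r\gtrsim|\xi_1|+|\xi_3|$. In Case 2, $\langle\xi\rangle\omega\gtrsim|\xi_2|$, so $\partial_2F$ is $(s-1)$-good. In both cases
$$\operatorname{med}(\xi)\lesssim\langle\xi\rangle\min(\sqrt\alpha+\omega,\sqrt\beta+\omega),$$
so $\operatorname{med}(D)F$ is $(s-1)$-good. We record three facts.

**(a)** For $|\sigma|\le s$, $\partial^\sigma F$ is $(s-|\sigma|)$-good if $\sigma$ involves two different variables. The same holds for $\partial^\sigma u_i$ and $\partial^\sigma b_i$ if $\sigma_i\ge1$, since incompressibility gives $|\xi_i\hat u_i|\le2\operatorname{med}(\xi)|\hat u|$.

**(b)** Split $F=\sum_jF^{(j)}$ according to which $|\xi_j|$ is largest. Then $\partial_iF^{(j)}$ is $(s-1)$-good for both $i\ne j$.

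**(c)** Each of $u,b$ has one $s$-good partial derivative.

Mixed norms below are written with the outermost norm first.

**Lemma 4.** *Let $g$ be low, $Y$ linear of order $s$, and $Q$ quadratic. Then*
$$\|gY\|+\|F\otimes F\|_{H^s}+\|Q\|_{H^2}\lesssim\varepsilon d, \tag{2.1}$$
$$\|g\|_{L^\infty_1L^2_2L^\infty_3}\lesssim(\varepsilon d)^{1/2},\qquad \|Q\|_{L^2_1L^\infty_{23}}\lesssim\varepsilon^{1/2}d^{3/2}. \tag{2.2}$$
*If $G$ is $1$-good, $\|Y\|+\|Y'\|\lesssim\varepsilon$, and $\partial_iY,\partial_jY'$ are good for some $i\neq j$, then*
$$\int|GYY'|\lesssim\varepsilon d^2. \tag{2.3}$$

*Proof.* We use $\|f\|_{L^\infty(\mathbb R)}^2\le2\|f\|_{L^2}\|f'\|_{L^2}$, as in [WZ]. Applying it in a different variable to each factor gives (2.3).

For (2.1), by (b) and (c) we may assume that $\partial_iY$ is good and $\partial_jg$ is $1$-good, with $j\ne i$. If $k$ is the third index,
$$\|gY\|\le\|g\|_{L^\infty_{jk}L^2_i}\|Y\|_{L^2_{jk}L^\infty_i}\lesssim\big(\|g\|_{H^1}\|\partial_jg\|_{H^1}\|Y\|\|\partial_iY\|\big)^{1/2}\lesssim\varepsilon d.$$
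The rest of (2.1) follows from Leibniz's rule.

Each piece of $g$ in (b) has $\partial_1g$ or $\partial_3g$ $1$-good. The squared norm in the first part of (2.2) is $\lesssim\|g\|_{H^1}\|\partial_ig\|_{H^1}$ for either $i=1$ or $i=3$, which proves that bound.

For the second part, Minkowski and Plancherel bound the norm by $\|\hat Q\|_{L^1_{23}L^2_1}$. By Leibniz's rule and Young's inequality, it suffices to show
$$\|\hat g\|_{L^1_{23}L^{4/3}_1}\lesssim\varepsilon^{1/4}d^{3/4}$$
for each piece of a low term. Let $\xi'$ denote its two good frequency variables, and set $\lambda=d/\varepsilon$ and $W=\langle\xi\rangle(1+|\xi'|/\lambda)$. Then $\|W\hat g\|\lesssim\varepsilon$. Moreover,
$$
W\ge\begin{cases}\langle\xi_k\rangle(1+|\xi_1|/\lambda)^{1/3}(1+|\xi_j|/\lambda)^{2/3},&\xi'=(\xi_1,\xi_j),\ \{j,k\}=\{2,3\},\\ \langle\xi_1\rangle^{1/2}\langle\xi'\rangle^{1/2}(|\xi'|/\lambda)^{3/4},&\xi'=(\xi_2,\xi_3).\end{cases}
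$$
In both cases $\|W^{-1}\|_{L^2_{23}L^4_1}\lesssim\lambda^{3/4}$, and Hölder's inequality finishes the proof. ∎

**Lemma 5.** $\displaystyle\int_0^Td^2\lesssim\varepsilon^2+\int_0^Td_0^2$.

*Proof.* Put $(\varsigma,\hat f)=(1,\hat u)$ where $\alpha\ge\beta$, and $(\varsigma,\hat f)=(-1,\hat b)$ elsewhere. Then $\|r(D)f\|_{H^s}\lesssim d_0$. Define
$$I=\operatorname{Re}\int\langle\xi\rangle^{2s}\frac{\varsigma\omega^2}{\Lambda\xi_2}\,\hat u\cdot\overline{i\hat b}\,d\xi.$$
Since $\omega^2/|\xi_2|\le\omega/|\xi|\lesssim1$, we have $|I|\lesssim\varepsilon^2$. The linear part of $\partial_t\operatorname{Re}(\hat u\cdot\overline{i\hat b})$ is
$$\Lambda\xi_2(|\hat b|^2-|\hat u|^2)-r^2\operatorname{Re}(\hat u\cdot\overline{i\hat b}).$$
The nonlinear part is $O(|\xi||\widehat{F\otimes F}||\hat F|)$. Writing $y=\|\omega(D)F\|_{H^s}$ and using (2.1), we get
$$I'\ge y^2-Cd_0^2-Cd_0y-C\varepsilon dy.$$
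Integrate in time and absorb. ∎

## 3. The energy estimate

Call a function of time *negligible* if its integral over every $[0,t]\subset[0,T]$ is $O(\varepsilon^3+\varepsilon\int_0^Td^2)$.

Differentiate $\|F\|^2+\sum_n\|\partial_n^sF\|^2$ in time. The pressure terms, the terms containing $\Lambda$, and the top-order transport terms cancel. What remains is the dissipation, comparable to $d_0^2$, and constant multiples of
$$\int\partial_n^kf_j\;\partial_j\partial_n^{s-k}f'\cdot\partial_n^sf'',\qquad1\le k\le s. \tag{3.1}$$
Here $(f,f',f'')$ is $(u,u,u)$ or a permutation of $(u,b,b)$.

**Proposition 6.** *The total contribution of the terms (3.1) is negligible.*

*Proof of Theorem 1, given Proposition 6.* With Lemma 5, the proposition gives
$$\varepsilon^2+\int_0^Td^2\lesssim\|F_0\|_{H^s}^2$$
whenever $\varepsilon$ is small. A continuity argument and approximation of the datum yield global existence and the uniform bound. By (2.1), $\|F\|_{L^4}^4$ is integrable in time. It is also Lipschitz, so it tends to zero. Interpolation gives decay in $W^{1,\infty}$. ∎

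The rest of this section and the next prove Proposition 6.

### Non-principal terms

Suppose that $j\ne n$ and $k<s$, or that $j=n$ and $k>1$. By (a), one of the first two factors in (3.1) is good, and the other has order at most $s-1$. If that other factor is low, use (2.1). Otherwise the good factor has order two and is $1$-good, and we use (b), (c) and (2.3). Either way, the integrand has $L^1$ norm $O(\varepsilon d^2)$.

### Principal terms

Put $(U,V)=\partial_n^s(u,b)$. Using $\partial_nf_n=-\sum_{j\ne n}\partial_jf_j$, and suppressing component indices, the remaining terms have the forms
$$\int\partial_ju\,UU,\qquad\int\partial_ju\,VV,\qquad\int\partial_jb\,UV,\qquad j\ne n.$$
Let $g,\partial_jg$ be low and let $Y,Y'$ be linear of order $s$. By Lemma 4, $\int\partial_jg\,YY'=O(\varepsilon d^2)$ in each of these situations:

- **(R1)** $Y$ or $Y'$ is good.
- **(R2)** $\partial_jY$ and $\partial_jY'$ are good (integrate by parts).
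- **(R3)** $\partial_jg$ is $1$-good, and $Y,Y'$ have good derivatives in two different directions.

In Case 2, $U$ and $V$ are good for $n=1,2$. For $n=3$, (R2) handles $j=1$, and (R3) handles $\int\partial_2b\,UV$. Also, (R2) handles $\int\partial_2u\,UU$ if $\mu_2>0$, and $\int\partial_2u\,VV$ if $\nu_2>0$.

In Case 1 we argue as follows.

- For $n=2$, the part of $(U,V)$ with $r>|\xi_2|/|\xi|$ is good. The other part has good $\partial_1$ and $\partial_3$ derivatives. So (R1) and (R2) handle everything.
- For $n=1$, $U$ and $\partial_3V$ are good. Only $\int\partial_2u\,VV$ remains, and (R2) handles it if $\nu_2>0$.
- For $n=3$, $V$ and $\partial_1U$ are good. Only $\int\partial_2u\,UU$ remains, and (R1) or (R2) handles it if $\mu_2+\mu_3>0$.

Three situations are left:

1. Case 2, $n=3$, $\mu_2\nu_2=0$.
2. Case 1, $n=1$, $\nu_2=0$.
3. Case 1, $n=3$, $\mu_2=\mu_3=0$.

### A normal form

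We use the substitution and symmetrization of [WZ, LWZ1, LWZZ]. Let $\mathbb P$ be the Leray projector, and put
$$N_u=\mathbb P(b\cdot\nabla b-u\cdot\nabla u),\qquad N_b=b\cdot\nabla u-u\cdot\nabla b,\qquad \phi=\Lambda^{-1}b-\nu_2\Lambda^{-2}\partial_2u.$$
In all three situations $\nu_2A=-\nu_2\mu_1\partial_1^2$. Hence
$$\partial_t\phi=\partial_2u+\nu_3\Lambda^{-1}\partial_3^2b+\partial_1G_0+\Lambda^{-1}N_b-\nu_2\Lambda^{-2}\partial_2N_u, \tag{3.2}$$
where $G_0=\nu_1\Lambda^{-1}\partial_1b-\mu_1\nu_2\Lambda^{-2}\partial_1\partial_2u$ is low and $(s-2)$-good.

Since $-\Delta p=\partial_iu_j\partial_ju_i-\partial_ib_j\partial_jb_i$, which is also a double divergence, (2.1) gives
$$\|\partial_n^sp\|_{H^1}\lesssim\varepsilon d. \tag{3.3}$$
Thus, up to errors of $L^2$ norm $O(\varepsilon d)$,
$$(\partial_t+u\cdot\nabla+A)U=(b\cdot\nabla+\Lambda\partial_2)V,\qquad(\partial_t+u\cdot\nabla+B)V=(b\cdot\nabla+\Lambda\partial_2)U.$$
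Let $\Sigma=U_iU_j+V_iV_j$. Integration by parts and (2.1) give
$$\frac d{dt}\int\phi_k\Sigma=\int\partial_t\phi_k\,\Sigma-\int\Lambda\partial_2\phi_k\,(U_iV_j+V_iU_j)+O(\varepsilon d^2). \tag{3.4}$$
The left side is negligible. Insert (3.2) on the right.

In situation 1, the last integral in (3.4) is handled by (R3), the term $\partial_1G_0$ by (R2), and $\nu_3=0$. Since $\partial_1U$ and $\partial_1V$ are good,
$$\|\Sigma\|_{L^2_1L^1_{23}}\lesssim\varepsilon^{3/2}d^{1/2}. \tag{3.5}$$
Together with (2.2), this handles the quadratic terms of (3.2).

In situation 2, all cubic terms containing $U$ are handled by (R1). The terms $\partial_3^2b\,VV$ and $\partial_1G_0\,VV$ are handled by (R2), as $G_0=0$ unless $\nu_1>0$. The term $N_b\Sigma$ is handled by (2.1), and $\nu_2=0$.

So $\int\partial_2u_k\,\Sigma$ is negligible in situations 1 and 2. One of its two summands was already negligible, hence both are.

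## 4. The gauge transformation

We treat situation 3, where $A=-\mu_1\partial_1^2$ and $\nu_3>0$. Since $\partial_3^su_3$ is good, only $u_h=(u_1,u_2)$ matters. From now on $U=\partial_3^su_h$.

Regard $\rho=U\otimes U$ as a column vector in $\mathbb R^4$, and let $\ell$ be the row vector representing the trace. For $a\in\mathbb R^2$, set $M_aU=s\,a_2U-U_2a$. Let $S(a)$ be the $4\times4$ matrix of $\rho\mapsto M_a\rho+\rho M_a^\top$. The remaining part of the energy identity is a constant multiple of
$$\mathcal P=\int\ell S(\partial_2u_h)\rho=2\int\big(s\,\partial_2u_2|U|^2-U_2\,\partial_2u_h\cdot U\big).$$
We must show that $\mathcal P$ is negligible. Write
$$\mathcal T=\partial_t+u_3\partial_3,\qquad\mathcal T_*\rho=\partial_t\rho+\partial_3(u_3\rho).$$

### Step 1. The equation for $\rho$

Let $\mathcal D$ denote any expression
$$\partial_1J_1+\partial_2J_2+\partial_3f_1+f_0,\qquad|J_i|\le|U|G\ \text{ with $G$ good},\qquad\|f_i\|_{L^1}\lesssim d^2.$$
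We have
$$\partial_tU+u\cdot\nabla U=M_{\partial_2u_h}U+\mu_1\partial_1^2U+(s\,\partial_1u_1\,U-U_1\partial_1u_h)+\Lambda\partial_2\partial_3^sb_h-\nabla_h\partial_3^sp+R.$$
Here $R$ consists of the non-principal commutator terms and $\partial_3^s(b\cdot\nabla b_h)$. Each term of the latter is a good function times a low one. Hence $\int|R||U|\lesssim\varepsilon d^2$.

Multiply by a component of $U$ and symmetrize. The horizontal transport gives $\nabla_h\cdot(u_h\rho)$, which is of type $\mathcal D$ by (2.1). The terms with an explicit $\partial_1$ are of type $\mathcal D$ by the product rule. For the terms $\partial_2\Gamma$, with $\Gamma=\partial_3^sb_i$ or $\partial_3^sp$, put $U'=\partial_3^{s-1}u_h$ and use
$$U\partial_2\Gamma=\partial_2(\Gamma U)-\partial_3(\Gamma\,\partial_2U')+\partial_3\Gamma\,\partial_2U'.$$
Here $\Gamma$ is $1$-good and $\partial_2U'$ is good. Therefore
$$\mathcal T_*\rho=S(\partial_2u_h)\rho+\Lambda\mathcal D.$$

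Define
$$\tilde\rho=\rho-S(\phi_h)\rho,\qquad c=-\nu_3\Lambda^{-1}S(\partial_3^2b_h).$$
Multiplication by $\Lambda\phi$ maps $\mathcal D$ into $\varepsilon\mathcal D$, by (2.1). The product $\partial_1G_0\,\rho$ is of type $\varepsilon\mathcal D$. A quadratic term times $\rho$ has $L^1$ norm $O(\varepsilon^2d^2)$, by (2.2) and the analogue of (3.5) for $\rho$. So does a product of two low terms with $\rho$, by (2.1). Thus (3.2) gives
$$\mathcal T_*(S(\phi_h)\rho)=S(\partial_2u_h)\rho-c\tilde\rho+\varepsilon\mathcal D.$$
Integrating this in space shows that $\mathcal P-\int\ell c\tilde\rho$ is negligible. Subtracting it from the equation for $\rho$ gives
$$\mathcal T_*\tilde\rho=c\tilde\rho+\Lambda\mathcal D. \tag{4.1}$$
Also $\ell\tilde\rho\simeq|\tilde\rho|\simeq|U|^2$, and $|\partial_1\tilde\rho|\le|U|G$ with $G$ good.

It remains to show that $\int\mathcal B\,dx_1$ is negligible, where
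$$\mathcal B(t,x_1)=\iint\ell c\tilde\rho\,dx_2dx_3.$$

### Step 2. Two compatibility identities

Let $\mathcal R$ denote any finite sum of terms
$$\partial_1G,\qquad\partial_2Q,\qquad G'g,$$
with $G,G'$ $2$-good, $Q$ quadratic, and $g$ low. For $1\le k\le5$,
$$\mathcal T\partial_3^ku_h=\Lambda\partial_2\partial_3^kb_h+\mathcal R. \tag{4.2}$$
To see this, write the nonlinearity in divergence form. The viscosity, the pressure and the horizontal divergences are of type $\mathcal R$. By (a), every term of $\partial_3^{k+1}(u_3u_h-b_3b_h)$ other than $u_3\partial_3^{k+1}u_h$ has the form $G'g$. Here we use $s\ge8$.

Let $\Pi$ be the Fourier projection onto $\{|\xi_2|\ge\xi_1^2\}$. Define the low terms
$$q=-\nu_3\Lambda^{-2}S(\partial_3^2u_h),\qquad h=\Pi\phi_3+\nu_3\Lambda^{-2}\partial_3u_2.$$
We claim that
$$\mathcal Tq=\partial_2c+\mathcal R,\qquad\mathcal Th=\partial_2u_3+\mathcal R,\qquad\partial_1q\text{ and }\partial_1h\text{ are $2$-good}. \tag{4.3}$$

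The first identity is (4.2) with $k=2$. For the second, apply $\Pi$ to the third component of (3.2), and use:

- $(N_b)_3=\nabla_h\cdot(b_hu_3-u_hb_3)$;
- $\partial_3^2b_3=-\partial_1\partial_3b_1-\partial_2\partial_3b_2$;
- $(1-\Pi)\partial_2f=\partial_1(m(D)\partial_1f)$ with $m$ bounded, for $f=u_3$ and $f=\partial_3b_2$;
- $\partial_3\Pi\phi_3$ is $2$-good.

These give $\mathcal T\Pi\phi_3=\partial_2u_3-\nu_3\Lambda^{-1}\partial_2\partial_3b_2+\mathcal R$. Now add $\nu_3\Lambda^{-2}$ times the second component of (4.2) with $k=1$.

In the last assertion of (4.3), only $\partial_1\Pi b_3$ needs an argument. Where $|\xi_3|\ge|\xi_1|$, it is controlled by $\partial_3b$. Where $|\xi_3|<|\xi_1|$ and $|\xi_2|\ge\xi_1^2$, we have $|\xi_2|/|\xi|\ge|\xi_1|/(2+|\xi_1|)$, so $|\xi_1|\lesssim\langle\xi\rangle\omega$. This proves (4.3).

### Step 3. An energy density on slices

Let $w$ collect $\partial_3^ku_h$ for $2\le k\le5$ and $\partial_3^k\Pi\phi_3$ for $1\le k\le3$. For $0<\theta\le\varepsilon$, set
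$$E(t,x_1)=\iint(\ell\tilde\rho+|w|^2)\,dx_2dx_3+\theta^2e^{-2x_1^2},\qquad K=E/\varepsilon^2.$$
The last term only ensures $E>0$. We replace $d$ by $d+\theta$ in all bounds, and let $\theta\to0$ at the end.

Let $\gamma(t,x_1)$ denote any nonnegative function with $\|\gamma\|_{L^2(dx_1)}\lesssim d$. It may change from line to line. Then $|\partial_1E|\le\sqrt E\,\gamma$, and so
$$\|E\|_{L^1}\lesssim\varepsilon^2,\qquad\|E\|_{L^\infty}\lesssim\varepsilon d. \tag{4.4}$$
Moreover,
$$\partial_tE=\mathcal B+\partial_1j_0+\eta_0,\qquad|j_0|\le\Lambda\sqrt E\,\gamma,\qquad\|\eta_0\|_{L^1}\lesssim\Lambda d^2. \tag{4.5}$$
For $\ell\tilde\rho$ this is (4.1). For $w=\partial_3^ku_h$, use $\mathcal T_*|w|^2=2w\cdot\mathcal Tw+\partial_3u_3|w|^2$, together with (4.2), (2.1) and the fact that $\nabla_hw$ and $\partial_3u_3$ are good. For $w=\partial_3^k\Pi\phi_3$, both $w$ and $\partial_tw$ are good, by (3.2).

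### Step 4. The gauge at a fixed damping rate

On a slice with $(t,x_1)$ fixed, write $|f|_{p,k}=\|f\|_{L^p_2W^{k,\infty}_3}$. A $2$-good function satisfies $|G|_{2,1}\le\gamma$. By the definition of $E$,
$$|\partial_3h|_{2,1}+\Lambda^2|q|_{2,2}\lesssim\varepsilon K^{1/2}. \tag{4.6}$$

For a complex constant $\kappa$ with $\operatorname{Re}\kappa>0$, define an operator on row vectors by
$$\mathcal L\Psi=X\Psi+\kappa\Psi+\Psi q,\qquad X=\partial_2+h\partial_3.$$
Integration from $x_2=-\infty$ along the curves of $X$ gives the unique bounded solution of $\mathcal L\Psi=f$. The integral converges because $q\in L^2_2L^\infty_3$. For the smooth right sides used below, the solution is smooth in $(t,x)$, has bounded derivatives on each slice, and is holomorphic in $\kappa$.

In this step derivatives are taken at fixed $\kappa$. Estimates are asserted where $|\kappa-K(t,x_1)|\le K(t,x_1)/2$, uniformly in $\kappa$. There we have
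$$|\mathcal L^{-1}f|_{\infty,k}\lesssim K^{1/p-1}|f|_{p,k},\qquad1\le p\le\infty,\quad0\le k\le2. \tag{4.7}$$
Indeed, along the curves of $X$, the vector $(\partial_3^j\mathcal L^{-1}f)_{j\le k}$ solves a linear ODE with damping $\kappa$. By (4.6), its other coefficients are bounded by a function $a(x_2)$ with $\|a\|_{L^2}\lesssim\varepsilon K^{1/2}$. Hence $\int_y^{x_2}a\le1+K(x_2-y)/4$, and
$$\|\mathcal L^{-1}f(x_2)\|_{W^{k,\infty}_3}\lesssim\int_{-\infty}^{x_2}e^{-K(x_2-y)/4}\|f(y)\|_{W^{k,\infty}_3}\,dy.$$
Hölder's inequality gives (4.7).

Define $\Psi=-\mathcal L^{-1}(\ell q)$ and $\Phi=\ell+\Psi$, so that
$$X\Phi+\kappa\Psi+\Phi q=0. \tag{4.8}$$
Then $\mathcal L\partial_1\Psi=-\partial_1h\,\partial_3\Psi-\Phi\,\partial_1q$. From (4.3) and (4.6)–(4.8),
$$
\begin{gathered}
|\Psi|_{\infty,2}\lesssim\varepsilon\Lambda^{-2},\qquad|\partial_1\Psi|_{\infty,1}\le\Lambda^{-2}K^{-1/2}\gamma,\\
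|\partial_2\Psi|+|\partial_2\partial_3\Psi|\lesssim\Lambda^{-2}\Big(\varepsilon K+\sum|g|\Big),
\end{gathered}\tag{4.9}
$$
where the sum runs over finitely many low terms.

We now show that $\Phi$ nearly solves the adjoint of (4.1). Let $\Theta=\mathcal T\Phi+\Phi c$. Apply $\mathcal T$ to (4.8), and use $[\mathcal T,X]=(\mathcal Th-Xu_3)\partial_3$. This gives
$$\mathcal L\Theta=\kappa\ell c+\Phi\,(Xc-\mathcal Tq+cq-qc)-(\mathcal Th-Xu_3)\,\partial_3\Phi.$$
Both parentheses are of type $\mathcal R$, by (4.3) and because $c$, $\partial_3c$ and $\partial_3u_3$ are $2$-good. Suppressing finite sums, we can write
$$\mathcal L\Theta=\kappa\ell c+Z\,(\partial_1G+\partial_2Q+G'g).$$
The entries of the row vector $Z$ are constant linear combinations of those of $\Phi$ and $\partial_3\Phi$. By (4.9),
$$|Z|_{\infty,1}\lesssim1,\qquad|\partial_1Z|\le K^{-1/2}\gamma,\qquad|\partial_2Z|\lesssim K+\sum|g|.$$

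Put $W=\mathcal L^{-1}(ZG)$, so that $|W|_{\infty,1}\le K^{-1/2}\gamma$. Direct calculation gives
$$
\begin{aligned}
\mathcal L(\Theta-\partial_1W-ZQ)={}&\kappa\ell c+\partial_1h\,\partial_3W+W\partial_1q-G\,\partial_1Z\\
&-\kappa ZQ-Q\,\partial_2Z-h\,\partial_3(ZQ)-QZq+ZG'g.
\end{aligned}
$$
Apply (4.7) with $p=2$ to the first line. The second line is bounded by $CK|Q|$ plus terms $C(|Q|+|\partial_3Q|+|G'|)|g|$. For the former use $p=\infty$. For the latter use $p=1$ and the first bound in (2.2). We obtain
$$|\Theta-\partial_1W|_{\infty,0}\lesssim K^{1/2}\gamma+K^{-1}\gamma^2+|Q|_{\infty,0}+(\varepsilon d)^{1/2}\gamma.$$
By (4.4), $\|E^{3/2}\|_{L^2}\lesssim\varepsilon^2d$ and $\|E\|_{L^2}\lesssim\varepsilon^{3/2}d^{1/2}$. With (2.2), it follows that
$$\int E\,\sup_\kappa|\Theta-\partial_1W|_{\infty,0}\,dx_1\lesssim\varepsilon d^2. \tag{4.10}$$

Define the energy correction
$$\mathcal C(t,x_1,\kappa)=\iint\Psi\tilde\rho\,dx_2dx_3.$$
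By (4.9),
$$|\mathcal C|\lesssim\varepsilon\Lambda^{-1}E,\qquad|\partial_1\mathcal C|\le\varepsilon\Lambda^{-1}\sqrt E\,\gamma. \tag{4.11}$$
By (4.1), $\partial_t\mathcal C=-\mathcal B+\iint(\Theta\tilde\rho+\Lambda\Psi\mathcal D)$. Integrating by parts on the slice gives
$$\partial_t\mathcal C=-\mathcal B+\partial_1j_1+\eta_1, \tag{4.12}$$
where $j_1=\iint(W\tilde\rho+\Lambda\Psi J_1)$ and
$$\eta_1=\iint\Big[(\Theta-\partial_1W)\tilde\rho-W\partial_1\tilde\rho-\Lambda\big(\partial_1\Psi J_1+\partial_2\Psi J_2+\partial_3\Psi f_1-\Psi f_0\big)\Big].$$
We have $\iint(|J_i|+|\partial_1\tilde\rho|)\le\sqrt E\,\gamma$ and $K^{-1/2}\sqrt E=\varepsilon$. Thus (4.9), (4.10), (4.4) and (2.1) give
$$|j_1|\le\varepsilon\sqrt E\,\gamma,\qquad\int\sup_\kappa|\eta_1|\,dx_1\lesssim\varepsilon d^2. \tag{4.13}$$

### Step 5. Choosing the damping rate

We cannot simply take $\kappa=K$, because $\partial_tK$ contains the bad term $\mathcal B$. Instead we let $\varepsilon^2\kappa$ equal the corrected density.

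Use $z=\varepsilon^2\kappa$ as the parameter. On $|z-E|\le E/4$, Cauchy's estimates applied to (4.11) and (4.13) give, for $k\le2$,
$$|\partial_z^k\mathcal C|\lesssim\varepsilon\Lambda^{-1}E^{1-k},\qquad|\partial_z^k\partial_1\mathcal C|\le\varepsilon\Lambda^{-1}E^{1/2-k}\gamma,\qquad|\partial_zj_1|\le\varepsilon E^{-1/2}\gamma.$$
By contraction and the implicit function theorem, the equation
$$z=E+\mathcal C(t,x_1,z)$$
has a unique solution $z(t,x_1)$ in this disc, and it is real and smooth. Evaluate all quantities at this $z$, and put
$$\mathcal C_*=z-E,\qquad m=\frac{\partial_z\mathcal C}{1-\partial_z\mathcal C}.$$
With primes denoting total $x_1$ derivatives,
$$|z'|\le\sqrt E\,\gamma,\qquad|m|\lesssim\varepsilon\Lambda^{-1},\qquad|m'|\le\varepsilon\Lambda^{-1}E^{-1/2}\gamma.$$

The chain rule gives $\partial_t\mathcal C_*=\partial_t\mathcal C+m(\partial_tE+\partial_t\mathcal C)$. By (4.5) and (4.12), $\mathcal B$ cancels inside the parentheses. Hence
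$$\partial_t\mathcal C_*+\mathcal B=(1+m)(j_1'-z'\partial_zj_1+\eta_1)+m(j_0'+\eta_0).$$
Integrate in $x_1$, and move the derivatives from $j_0,j_1$ onto $m$. There are no boundary terms, since $j_0,j_1\in L^1$. The bounds above yield
$$\Big|\frac d{dt}\int\mathcal C_*\,dx_1+\int\mathcal B\,dx_1\Big|\lesssim\varepsilon d^2,\qquad\Big|\int\mathcal C_*\,dx_1\Big|\lesssim\varepsilon^3.$$
Integrate in time and let $\theta\to0$. Then $\int\mathcal B\,dx_1$ is negligible. This proves Proposition 6 and Theorem 1. ∎

## 5. Large data: proof of Theorem 2

Let $\bar F_\Lambda=(\bar u,\bar b)$ solve the linearization of (1.1) with datum $F_0$. It is bounded in $H^{s+1}$, uniformly in $t$ and $\Lambda$. Put $Z^\pm=\bar u\pm\bar b$ and $\zeta^\pm=e^{\mp i\Lambda\xi_2t}\hat Z^\pm$. Then
$$\partial_t\zeta^\pm=-\tfrac12r^2\zeta^\pm-\tfrac12(\alpha-\beta)e^{\mp2i\Lambda\xi_2t}\zeta^\mp.$$
Fix $t$ and $\xi$ with $\xi_2\ne0$. One integration by parts in Duhamel's formula shows that $\zeta^\pm\to e^{-tr^2/2}\hat Z_0^\pm$ as $\Lambda\to\infty$. By dominated convergence,
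$$Z^\pm(t)-\big(e^{-t(A+B)/2}Z_0^\pm\big)(\cdot\pm\Lambda te_2)\to0\quad\text{in }H^{s+1}. \tag{5.1}$$

Since $r>0$ almost everywhere, we can fix $T$ with $\|e^{-T(A+B)/2}F_0\|_{H^s}<\varepsilon_0/2$. In these variables, the residual of $\bar F_\Lambda$ in (1.1) is $Z^\mp\cdot\nabla Z^\pm$. By (5.1), (1.2) and dominated convergence, it tends to zero in $L^1(0,T;H^s)$.

By (P) and (5.1), for large $\Lambda$ the solution exists up to time $T$ and $\|F(T)\|_{H^s}<\varepsilon_0$. Theorem 1 applies from time $T$, because $\varepsilon_0$ does not depend on $\Lambda$. ∎

## 6. Instability: proof of Theorem 3

If $(\star)$ fails then, after exchanging $x_1$ and $x_3$ if necessary, one of the following holds:

- **(I)** $\mu_1=\mu_3=0$.
- **(II)** $\nu_1=\nu_3=\mu_3=0$.
- **(III)** $\mu_2=\mu_3=\nu_2=\nu_3=0$.
- **(IV)** $\nu_1=\nu_3=0$ and $\mu_1,\mu_3>0$.

In proving (a), we may assume that all solutions considered are global, since otherwise we are done. Let $\bar F$ be an approximate solution with residual $R$, and put $\tilde F=F-\bar F$. Then
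$$
\begin{aligned}
\tfrac12\tfrac d{dt}\|\tilde F\|^2+\|A^{1/2}\tilde u\|^2\le{}&C\|\nabla\bar u\|_\infty\|\tilde F\|^2+|\langle R,\tilde F\rangle|\\
&+\int(\tilde b\cdot\nabla\bar b)\cdot\tilde u-\int(\tilde u\cdot\nabla\bar b)\cdot\tilde b.
\end{aligned}\tag{6.1}
$$
Also,
$$\|\nabla F\|^2\ge\|\nabla\bar F\|^2-2\|\tilde F\|\|\Delta\bar F\|. \tag{6.2}$$
So it suffices to find approximate solutions that are bounded in $H^2$, develop a large gradient, and have $L^2$ error tending to zero.

### Cases (I)–(III): a weak, wide shear

The mechanism is phase mixing. In case (III) it is that of Alfvén waves [HP]. For large $L$, put
$$y=(x_1/L,\ x_2/L^2,\ x_3),\qquad\tau=L^{-3/2}t.$$
Choose $\psi(y),\chi(y)\in C_c^\infty$, put $v=\partial_3\psi$, and require $\chi\,\partial_3v\not\equiv0$. Let $(j,k,c)=(1,2,0)$ in cases (I) and (II), and $(j,k,c)=(2,1,\Lambda)$ in case (III). With derivatives taken in $x$, define the divergence-free fields
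$$S=L^{-3/2}(e_j\partial_3-e_3\partial_j)\psi,\qquad P=L^{-3/2}(e_k\partial_j-e_j\partial_k)(\chi\sin\vartheta),\qquad\vartheta=x_j+ct-\tau v.$$
Take $\bar F=(S+P,0)$, $(S,P)$ and $(S+P,P)$ in cases (I), (II) and (III), respectively. Let $F_0=\bar F(0)$.

The Jacobian of $y\mapsto x$ is $L^3$. So, for small $\psi$ and $\chi$, we have $\|F_0\|_{H^s}\le\varepsilon$ for all $L\ge1$. Fix such profiles and any $\tau_0$. Constants may now depend on these choices and on $\Lambda$. For $\tau\le\tau_0$,
$$S=L^{-3/2}\big(ve_j+O(L^{-1})\big),\qquad P=L^{-3/2}\big(\chi\cos\vartheta\,e_k+O(L^{-1})\big).$$
These expansions may be differentiated in $\tau$, $y$ and $x_j+ct$.

The following quantities are $O(L^{-7/2})$ pointwise:

- $AS$ and $\Lambda\partial_2S$, since $\mu_3=0$.
- $S\cdot\nabla S$, $P\cdot\nabla S$ and $P\cdot\nabla P$, since the leading derivative falls on a slow variable.
- $AP$ in cases (I) and (III), and $BP$ in cases (II) and (III), since these operators are then multiples of $\partial_k^2$.
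- $(\partial_t-\Lambda\partial_2+S\cdot\nabla)P$, since the leading terms $\pm L^{-3}v\chi\sin\vartheta\,e_k$ cancel.
- $\Lambda\partial_2P$ in cases (I) and (II).

They account for the whole residual. Its support has volume $O(L^3)$, so $\|R\|\lesssim L^{-2}$. Since $\|\nabla\bar F\|_\infty\lesssim L^{-3/2}$, (6.1) and Gronwall's inequality give $\|\tilde F\|\lesssim L^{-1/2}$ for $\tau\le\tau_0$.

The family $\bar F$ is bounded in $H^2$, and $S_k=0$. By the Riemann–Lebesgue lemma, at $\tau=\tau_0$,
$$\|\nabla\bar F\|^2\ge\|\partial_3P_k\|^2\longrightarrow\tfrac12\int\big(|\partial_3\chi|^2+\tau_0^2|\chi\,\partial_3v|^2\big)\,dy.$$
Choose $\tau_0$ large, then $L$ large, and apply (6.2).

### Case (IV): magnetic relaxation

Here viscosity destroys shears. We use a slow relaxation of the field that creates a current sheet. A related two-and-a-half-dimensional ansatz appears in [BFV] for Moffatt's relaxation equation.

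**The profile.** Write $x'=(x_1,x_3)$, $\nabla'=(\partial_1,\partial_3)$ and $A'=-\mu_1\partial_1^2-\mu_3\partial_3^2$. Let
$$v=\Omega(|x'|^2)(-x_3,0,x_1),$$
where $\Omega$ is smooth, positive on $[0,1)$, and zero on $[1,\infty)$. Then $v$ has a compactly supported stream function, and $v\cdot\nabla v=\nabla p_0$ with $p_0\in C_c^\infty(\mathbb R^2)$.

The operator
$$\mathcal Mg=-v\cdot\nabla'(A')^{-1}\operatorname{div}'(vg)$$
is bounded on every $H^k(\mathbb R^2)$. On $L^2$ it is self-adjoint and nonnegative. Its kernel consists of the $g$ with $\operatorname{div}'(vg)=0$, that is, those that are radial in the unit disc.

Take a radial $\zeta\in C_c^\infty(\mathbb R^2)$ equal to $|x'|^4$ for $|x'|\le2$. Put $g_0=\partial_1\partial_3\zeta$, which equals $8x_1x_3$ there. By the spectral theorem,
$$e^{-\tau\mathcal M}g_0\to g_0\mathbf 1_{|x'|>1}\quad\text{in }L^2\text{ as }\tau\to\infty.$$
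The limit is not in $H^1$, so $\|\nabla'e^{-\tau\mathcal M}g_0\|_{L^2}\to\infty$.

For a nonzero $\chi(y)\in C_c^\infty(\mathbb R)$, define
$$g=\chi e^{-\tau\chi^2\mathcal M}g_0,\qquad w=\chi(A')^{-1}(v\cdot\nabla'g),\qquad\Gamma=\chi\,\partial_3\zeta\,e_1+\chi v\int_0^\tau w.$$
Then
$$A'w=\chi v\cdot\nabla'g,\qquad\partial_\tau g=\chi v\cdot\nabla'w,\qquad\operatorname{div}'\Gamma=g. \tag{6.3}$$
The functions $g$ and $\Gamma$ are smooth and supported in a fixed compact set of $(x',y)$. The function $v\cdot\nabla'g$ is even in $x'$ and has mean zero, so its Fourier transform in $x'$ is $O(|\xi'|^2)$. Hence $w$ is smooth in $\tau$ with values in $H^\infty(dx'dy)$. By Fatou's lemma,
$$\|\nabla'g(\tau)\|_{L^2(dx'dy)}\to\infty. \tag{6.4}$$

**The approximate solution.** Put $y=\delta^2x_2$ and $\tau=\delta^2t$, and define the divergence-free fields
$$\bar b=\delta(\chi v+ge_2)-\delta^3\partial_y\Gamma,\qquad\bar u=\delta^2\,\mathbb P(we_2).$$
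A profile $f(x',y)$ has $L^2(dx)$ norm $\delta^{-1}\|f\|_{L^2(dx'dy)}$. Take $F_0=(0,\bar b(0))\in C_c^\infty$. For small $\chi$, we have $\|F_0\|_{H^s}\le\varepsilon$ for all $\delta\le1$. Also $\|\tilde F(0)\|=O(\delta)$.

Fix $\chi$ and $\tau_0$. The difference $\mathbb P(we_2)-we_2$ is a gradient. In the variables $(x',y)$ it is given by a uniformly bounded multiplier that tends to zero almost everywhere. So it tends to zero in $C([0,\tau_0];H^k(dx'dy))$ for every $k$. In particular, $\|\nabla\bar u\|_\infty\lesssim\delta^2$.

Use (6.3), and absorb gradients, including $\delta^2\nabla(\chi^2p_0)$, into the pressure. The residuals are, in $L^2(dx)$,
$$R_u=-\Lambda\delta^3\partial_y(\chi v+ge_2)+O(\delta^3),\qquad R_b=o(\delta^2).$$
Each component of $\chi v+ge_2$ is the $x'$-divergence of a smooth compactly supported profile. Therefore
$$|\langle R,\tilde F\rangle|\le C\delta^2\|\nabla'\tilde u\|+o(\delta^2)\|\tilde F\|.$$

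**The error.** Rotation by $\pi$ about the $x_2$ axis preserves (1.1), $F_0$ and $\bar F$. By uniqueness, $\tilde u'=(\tilde u_1,\tilde u_3)$ is odd in $x'$. Poincaré's inequality on a disc centred at the origin gives
$$\|\tilde u'\|_{L^2(\operatorname{supp}\bar b)}\lesssim\|\nabla'\tilde u\|.$$
Incompressibility gives $\|\nabla\tilde u_2\|\lesssim\|\nabla'\tilde u\|$ and
$$\int(\tilde b\cdot\nabla\bar b_2)\,\tilde u_2=-\int\bar b_2\,\tilde b\cdot\nabla\tilde u_2.$$
Finally, $\|\bar b\|_{W^{1,\infty}}\lesssim\delta$ and $\|\partial_2\bar b\|_\infty\lesssim\delta^3$. So the two integrals in (6.1) are bounded by
$$C\delta\|\nabla'\tilde u\|\|\tilde b\|+C\delta^3\|\tilde F\|^2.$$
Absorbing $\|\nabla'\tilde u\|$ into the dissipation gives
$$\tfrac d{dt}\|\tilde F\|^2\le C\delta^2\|\tilde F\|^2+o(\delta^2).$$
Hence $\|\tilde F\|\to0$ as $\delta\to0$, uniformly for $t\le\tau_0\delta^{-2}$.

The family $\bar F$ is bounded in $H^2$, and $\|\nabla\bar F\|\ge\|\nabla'g(\tau)\|_{L^2(dx'dy)}$. Choose $\tau_0$ large using (6.4), then $\delta$ small, and apply (6.2). This proves (a).

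### Genericity

Let $\mathcal E_n$ be the set of data in $H^s$ whose solutions are global with $\sup_t\|F\|_{H^3}\le n$. It is closed, by continuous dependence and the continuation criterion.

Suppose $\mathcal E_n$ contains a ball. We may take its centre $F_0$ in $H^\infty$. By (a) and the continuation criterion, there is a smooth solution $F'$ whose datum is smaller than the radius, with $\|F'(T)\|_{H^3}\ge2n+1$ at some time $T$ within its lifespan.

By (1.2), the approximate solutions $F+F'(\cdot-je_1)$ have residuals tending to zero in $L^1(0,T;H^3)$ as $j\to\infty$. By (P), for large $j$ the solution with datum $F_0+F_0'(\cdot-je_1)$ has $H^3$ norm greater than $n$ at time $T$. This datum lies in the ball, a contradiction.

Thus each $\mathcal E_n$ is nowhere dense, which proves (b). ∎
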